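\documentclass[leqno,11pt]{amsart}

\usepackage{amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\def\hook{\upharpoonright}
\def\forces{\Vdash}
\def\Null{\mathcal N}
\def\Me{\mathcal M}
\def\ZFC{\mathsf{ZFC}}
\def\BA{\mathsf{BA}}
\def\OCA{\mathsf{OCA}}
\def\CH{\mathsf{CH}}
\def\baire{\omega^\omega}
\def\cantor{2^\omega}
\def\mfb{\mathfrak b}
\def\mfq{\mathfrak q_0}
\def\P{\mathbb P}
\def\L{\mathbb L}
\def\U{\mathcal U}
\def\F{\mathcal F}
\def\add{{\rm add}}
\def\cov{{\rm cov}}
\def\non{{\rm non}}

\title{Baumgartner's Axiom, the Additivity of Measure and $Q$-Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

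\begin{document}

\begin{abstract}
We prove that Baumgartner's axiom $\BA$ implies that every union of $\aleph_1$ null sets is null, so that all cardinals in Cicho\'n's diagram exceed $\aleph_1$. The same argument applies to Todor\v{c}evi\'c's Open Coloring Axiom. We also prove that under $\BA$ every set of reals of size $\aleph_1$ is a $Q$-set. This last statement turns out to be equivalent to the topological Baumgartner axiom for Cantor or Baire space. We show that it is consistent with $\cov(\Me)=\aleph_1$, which answers a question of A.~Miller. Finally, three of Switzer's Lipschitz variants of $\BA$ are shown to be equivalent.
\end{abstract}

\maketitle

\section{Introduction}

{\em Baumgartner's axiom}, $\BA$, says that any two $\aleph_1$-dense sets of reals are order isomorphic. Its consistency dates from 1973 \cite{Baum73}, but little has been published about what it implies for the cardinal characteristics of the continuum. The two classical results are that $\BA$ implies $2^{\aleph_0}=2^{\aleph_1}$, due to Abraham, Rubin and Shelah \cite{ARS85}, and that it implies $\mfb>\aleph_1$, due to Todor\v{c}evi\'c \cite{Tod88,Tod89}. Switzer \cite{Lip} recently introduced variants of $\BA$ for Lipschitz maps. He showed that the strong variants make every cardinal in Cicho\'n's diagram larger than $\aleph_1$, and pointed out that this is open for $\BA$ itself. Our first theorem settles the problem.

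\begin{theorem}[See Theorem \ref{increasing} and Corollary \ref{BAadd}]\label{addintro}
$\BA$ implies $\add(\Null)>\aleph_1$. Todor\v{c}evi\'c's Open Coloring Axiom $\OCA$ implies $\add(\Null)=\aleph_2$.
\end{theorem}

Both parts come from one construction: if $\add(\Null)=\aleph_1$ then there is an increasing set in the sense of Avraham and Shelah. The second part strengthens the theorem from \cite{Tod89} that $\OCA$ implies $\mfb=\aleph_2$, and we have not found it in the literature. It is not a special case of the first, since $\OCA$ does not imply $\BA$ even together with Martin's Axiom \cite{Notaro}.

Next we consider the topological axioms of Stepr\=ans and Watson \cite{SW87}. A subset of a space is {\em $\kappa$-dense} if it meets each nonempty open set in exactly $\kappa$ points.

\begin{definition}
$\BA_\kappa(Z)$ says that any $\kappa$-dense subset of the space $Z$ can be carried onto any other by an autohomeomorphism of $Z$. We write $\BA(Z)$ when $\kappa=\aleph_1$.
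\end{definition}

Baldwin and Beaudoin \cite{BB89} derived $\BA(\cantor)$ and $\BA(\baire)$ from $\mathfrak p>\aleph_1$. By results of Medini and Switzer, both axioms have the two classical consequences of $\BA$, see \cite{weakBA}. We identify these axioms exactly. A set of reals is a {\em $Q$-set} if all of its subsets are relatively $F_\sigma$, and $\mfq$ is the least size of a set of reals which is not a $Q$-set.

\begin{theorem}\label{Qintro}
The following are equivalent.
\begin{enumerate}
\item $\mfq>\aleph_1$.
\item $\BA(\cantor)$.
\item $\BA(\baire)$.
\item For all $A,B\subseteq\cantor$ of size $\aleph_1$ there is a continuous injection from $A$ into $B$.
\end{enumerate}
They follow from $\BA$, and from $\BA(Z)$ for any nonempty perfect Polish space $Z$.
\end{theorem}

So asking how much of Theorem \ref{addintro} holds for $\BA(\cantor)$ leads to an old problem: is $\cov(\Me)<\mfq$ consistent? Brendle \cite{Brendle} attributes this question to A.~Miller, and it is asked again in \cite[Problem 1]{BMZ}. Brendle proved that the closely related cardinal $\mathfrak{ap}\le\mfq$ is at most $\cov(\Me)$. Judah and Shelah \cite{JS91} obtained an uncountable $Q$-set together with $\mathfrak d=\aleph_1$, but then $\mfq=\aleph_1$. We answer Miller's question.

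\begin{theorem}[See Theorem \ref{consistency} and Corollary \ref{borel}]\label{conintro}
It is consistent that $\cov(\Me)=\aleph_1<\mfq=2^{\aleph_0}=\aleph_2$. In particular $\BA(\cantor)$ is consistent with $\cov(\Me)=\aleph_1$. It is also consistent with the Borel conjecture.
\end{theorem}

Lastly we return to the Lipschitz axioms, whose definitions are recalled in Section 5. The next theorem answers Question 2 of \cite{Lip}, and answers Question 1 there for three of the four axioms.

\begin{theorem}\label{lipintro}
$\BA_{\rm Lip}(\cantor)$, $\BA_{\rm Lip}(\baire)$ and $\overline{\BA}_{\rm Lip}(\baire)$ are equivalent. They imply $\add(\Null)>\aleph_1$ and $\mfq>\aleph_1$, and hence $2^{\aleph_0}=2^{\aleph_1}$.
\end{theorem}

After a few preliminaries, Sections 2, 3, 4 and 5 prove Theorems \ref{addintro}, \ref{Qintro}, \ref{conintro} and \ref{lipintro} in that order. Only Section 4 uses forcing. Section 6 lists some remaining problems.

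\subsection{Preliminaries}

We refer to \cite{Jech} for forcing, to \cite{BJ} for cardinal characteristics and to \cite{Kechris} for descriptive set theory. ``Almost all'' means all but finitely many, and $s\sqsubseteq t$ means that $s$ is an initial segment of $t$. A {\em slalom} is a sequence $\varphi$ of finite subsets of $\omega$. It {\em captures} $g\in\baire$ if $g(n)\in\varphi(n)$ for almost all $n$.

\begin{fact}[Bartoszy\'nski, see \cite{BJ}]\label{slalom}
Let $h\in\baire$ tend to infinity. Then $\add(\Null)>\aleph_1$ if and only if any $\aleph_1$ elements of $\baire$ are captured by a single slalom $\varphi$ with $|\varphi(n)|\le h(n)$ for all $n$.
\end{fact}

\begin{fact}[See \cite{BMZ}]\label{qfacts}
$\mfq\le\min\{\mfb,\non(\Null)\}$, and $2^\kappa=2^{\aleph_0}$ for all infinite $\kappa<\mfq$.
\end{fact}

We also use two elementary observations. A subset of a Polish space of size less than $\mfb$ is covered by countably many compact sets. Every uncountable subset of $\cantor$ has a subset which is $\aleph_1$-dense in some perfect set.

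\section{Increasing Sets and the Null Ideal}

The following notion comes from \cite{AS81,ARS85}.

\begin{definition}
An uncountable $I\subseteq\mathbb R$ is {\em increasing} if for every $k\ge1$, every uncountable family of pairwise disjoint $k$-tuples from $I$ has members $x,y$ with $x_l<y_l$ for all $l<k$.
\end{definition}

\begin{theorem}\label{increasing}
If $\add(\Null)=\aleph_1$ then there is an increasing set.
\end{theorem}

The idea is to let each real list finitely many values of earlier reals, in such a way that the lists end-extend one another. Two lists then compare lexicographically in the same way as their extensions. The next lemma provides the lists. It is a weak form of the coherence of the sets $\{\xi\le\alpha\mid\rho(\xi,\alpha)\le n\}$ in \cite{Walks}.

\begin{lemma}\label{lists}
There are finite sequences $F_n(\alpha)$ of countable ordinals, for $n<\omega$ and $\alpha<\omega_1$, such that $|F_n(\alpha)|\le n$ and the following holds. If $\alpha<\beta$ then, for almost all $n$, $\alpha$ occurs in $F_n(\alpha)$ and $F_n(\alpha)$ is a proper initial segment of $F_n(\beta)$.
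\end{lemma}

\begin{proof}
We proceed by recursion, also arranging that $n-|F_n(\alpha)|\to\infty$. Let $F_0(0)$ be empty and $F_n(0)=\langle0\rangle$ for $n>0$. Given $\beta>0$, let $\alpha_0\le\alpha_1\le\cdots$ be cofinal in $\beta$. Choose $k_0<k_1<\cdots$ so that for all $n\ge k_j$,
\[F_n(\alpha_0)\sqsubseteq\dots\sqsubseteq F_n(\alpha_j)\quad\text{and}\quad|F_n(\alpha_j)|<n-j.\]
Put $F_n(\beta)=F_n(\alpha_j)^\frown\beta$ for $k_j\le n<k_{j+1}$, and let $F_n(\beta)$ be empty for $n<k_0$.
\end{proof}

For positive integers $N_0,\dots,N_{n-1}$ let
\[W(N_0,\dots,N_{n-1})=n\Bigl((n+1)\prod_{m<n}(N_m+1)^m\Bigr)^n.\]
The exact value is unimportant. What matters is that the bound in the next lemma does not depend on $N_n$.

\begin{lemma}\label{saving}
Assume that there is no increasing set, and let $g_\alpha\in\baire$ for $\alpha<\omega_1$.
\begin{enumerate}
\item Some slalom $\varphi$ captures every $g_\alpha$.
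\item If $g_\alpha(n)<N_n$ for all $\alpha$ and $n$, then $\varphi$ can be chosen so that $|\varphi(n)|\le W(N_0,\dots,N_{n-1})$ for all $n$.
\end{enumerate}
\end{lemma}

Part (1) is essentially Todor\v{c}evi\'c's theorem on $\mfb$. We include its proof because the same set works for both parts.

\begin{proof}
Well order $\omega^{<\omega}$ first by length and then lexicographically, and give $(\omega^{<\omega})^\omega$ the resulting lexicographic order. This order embeds into $\mathbb R$, by a scheme of nested closed intervals. Define $x_\alpha\in(\omega^{<\omega})^\omega$ by letting $x_\alpha(n)$ be the result of replacing each entry $\xi$ of $F_n(\alpha)$ with $g_\xi(n)$. The $x_\alpha$ are distinct, as one sees by comparing lengths.

Since $\{x_\alpha\mid\alpha<\omega_1\}$ is not increasing, there are $k$ and pairwise disjoint tuples $\langle y_i^0,\dots,y_i^{k-1}\rangle$, $i<\omega_1$, from this set such that
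\begin{equation}\label{bad}
\text{there are no $i,j$ with $y^l_i<y^l_j$ for all $l<k$.}
\end{equation}
Thinning out and permuting coordinates, we may assume that $y_i^0$ always has the least index in its tuple. We may then also assume that there is a single $n_0\ge k$ with $y_i^0(n)\sqsubseteq y_i^l(n)$ for all $i$, all $l<k$ and all $n\ge n_0$. Call $\langle|y_i^l(n)|\mid l<k\rangle$ the {\em shape} of $i$ at $n$. There are at most $(n+1)^k$ shapes at $n$. If $i$ and $j$ have the same shape at $n\ge n_0$, then
\begin{equation}\label{same}
y_i^0(n)<y_j^0(n)\quad\text{implies}\quad y_i^l(n)<y_j^l(n)\text{ for all }l<k.
\end{equation}

For $n\ge n_0$ let $\Phi(n)=\{y_i^0(n)\mid i<\omega_1\}$, and let $\varphi(n)$ be the set of all entries of members of $\Phi(n)$. Let $\varphi(n)=\emptyset$ for $n<n_0$. Given $\alpha$, some $y_i^0$ equals $x_\beta$ with $\beta>\alpha$. Hence $g_\alpha(n)\in\varphi(n)$ for almost all $n$. It remains to bound $|\Phi(n)|$.

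For (1), suppose that $\Phi(n)$ is infinite. Choose $i_0,i_1,\dots$ with the same shape at $n$ and with pairwise distinct $y^0_{i_m}(n)$. By (\ref{same}), for each $l$ the sequences $y^l_{i_m}\hook(n+1)$ are pairwise distinct. They lie in the well ordered set $(\omega^{<\omega})^{n+1}$. So, after passing to a subsequence $k$ times, they increase with $m$ for every $l$. This contradicts (\ref{bad}).

For (2), suppose that $i$ and $j$ have the same shape at $n\ge n_0$ and that $y_i^l\hook n=y_j^l\hook n$ for all $l<k$. Then (\ref{bad}) and (\ref{same}) give $y_i^0(n)=y_j^0(n)$. There are at most $\prod_{m<n}(N_m+1)^m$ sequences of the form $x_\alpha\hook n$. Therefore
\[|\Phi(n)|\le\Bigl((n+1)\prod_{m<n}(N_m+1)^m\Bigr)^k.\]
As $k\le n$ and each member of $\Phi(n)$ has at most $n$ entries, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{increasing}]
Assume there is no increasing set and let $g_\alpha\in\baire$ for $\alpha<\omega_1$. By Fact \ref{slalom} it suffices to capture these functions by a slalom $\varphi$ with $|\varphi(n)|\le n$. By Lemma \ref{saving}(1), after changing each $g_\alpha$ in finitely many places there is a $b\in\baire$ with $g_\alpha(n)<b(n)$ for all $\alpha$ and $n$.

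We define $0=l_0<l_1<\cdots$, writing $I_k=[l_k,l_{k+1})$ and $M_k=\prod_{n\in I_k}b(n)$. If $k=2j+e$ with $e<2$, we require
\[l_k\ge W(M_e,M_{e+2},\dots,M_{k-2}).\]
This can be arranged, because the right side depends only on $l_0,\dots,l_{k-1}$ and is $0$ when $k<2$.

For each $e<2$ apply Lemma \ref{saving}(2) to the functions $j\mapsto g_\alpha\hook I_{2j+e}$, coding $g_\alpha\hook I_k$ by a number below $M_k$. We obtain sets $S_k$ of at most $l_k$ functions on $I_k$ such that, for every $\alpha$, $g_\alpha\hook I_k\in S_k$ for almost all $k$. For $n\in I_k$ let $\varphi(n)=\{s(n)\mid s\in S_k\}$. Then $|\varphi(n)|\le l_k\le n$, and $\varphi$ captures every $g_\alpha$.
\end{proof}

\begin{corollary}\label{BAadd}
$\BA$ implies $\add(\Null)>\aleph_1$, and $\OCA$ implies $\add(\Null)=\aleph_2$.
\end{corollary}

\begin{proof}
Every uncountable $I\subseteq\mathbb R$ has a subset $J$ which is order isomorphic to an $\aleph_1$-dense set. Under $\BA$ there is an order reversing bijection $f:J\to J$. Any uncountable family of pairwise disjoint pairs $(x,f(x))$ then shows that $I$ is not increasing. Under $\OCA$ there are no increasing sets by \cite[Proposition 8.4]{Tod89}, and $\add(\Null)\le\mfb=\aleph_2$, also by \cite{Tod89}.
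\end{proof}

\section{$Q$-Sets and the Topological Baumgartner Axioms}

In this section we prove Theorem \ref{Qintro}. We begin by checking that item (4) of that theorem follows from each of the axioms involved.

\begin{lemma}\label{reduction}
Let $Z$ be a nonempty perfect Polish space in which every $\aleph_1$-dense set injects continuously into every other. Then item (4) of Theorem \ref{Qintro} holds.
\end{lemma}

\begin{proof}
Let $A,B\subseteq\cantor$ have size $\aleph_1$. Since $Z$ contains a copy of $\cantor$, the set $A$ embeds into an $\aleph_1$-dense subset of $Z$. The set $B$ has a subset which is $\aleph_1$-dense in a perfect set. Removing a countable dense subset of that perfect set, we see that $B$ contains a copy of an $\aleph_1$-dense subset of $\baire$. As $Z$ contains a dense copy of $\baire$, it follows that $B$ contains a copy of an $\aleph_1$-dense subset of $Z$.
\end{proof}

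An order isomorphism between dense sets of reals is a homeomorphism, so the lemma applies to $\BA$ as well as to $\BA(Z)$. It remains to show that (4) implies (1), and that (1) implies (2) and (3).

\subsection{From Injections to $Q$-Sets}

The proof uses a set in which each real codes its predecessors, as in \cite{KV}. It also uses a descending sequence of clubs, in the manner of Devlin and Shelah's proof of the weak diamond \cite{DS}.

\begin{theorem}\label{Qthm}
Suppose that for all $A,B\subseteq\cantor$ of size $\aleph_1$ there is a continuous injection from $A$ into $B$. Then $\mfq>\aleph_1$.
\end{theorem}

\begin{proof}
Identify each $x\in\cantor$ with a sequence of columns $(x)_i\in\cantor$. Let $\pi_0$ be the identity and let $\pi_i(x)=(x)_i$ for $i>0$. Let $x_0$ be constantly $0$. For $0<\alpha<\omega_1$ choose $x_\alpha$ so that its columns of positive index enumerate $\{x_\xi\mid\xi<\alpha\}$, using column $0$ to make $x_\alpha$ new. Put $A=\{x_\alpha\mid\alpha<\omega_1\}$. Each $\pi_i$ maps $A$ continuously into $A$, and
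\[\{\pi_i(x_\alpha)\mid i<\omega\}=\{x_\xi\mid\xi\le\alpha\}.\]
We show that $A$ is a $Q$-set. Fix $X\subseteq A$, which we may assume is infinite. For a club $C\subseteq\omega_1$ let $C(\delta)$ be the least element of $C$ above $\delta$.

\begin{claim}
For every club $C$ there are a club $C'\subseteq C$ and a continuous $f:A\to X^\omega$ such that, for each $\delta\in C'$, every $x_\alpha\in X$ with $\alpha<C(\delta)$ occurs in the sequence $f(x_\delta)$.
\end{claim}

\begin{proof}[Proof of Claim]
Choose distinct $t_\beta\in X^\omega$, for $\beta<\omega_1$, so that every $x_\alpha\in X$ with $\alpha<C(\beta)$ occurs in $t_\beta$. Since $X^\omega$ embeds into $\cantor$, there is a continuous injection $f:A\to\{t_\beta\mid\beta<\omega_1\}$. Write $f(x_\delta)=t_{\beta(\delta)}$. The map $\delta\mapsto\beta(\delta)$ is injective, so by Fodor's lemma $\beta(\delta)\ge\delta$ on some club $C'\subseteq C$.
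\end{proof}

Let $C_0=\omega_1$, and let $C_{n+1}$ and $f_n$ be given by applying the claim to $C_n$. Each of the sets
\[X_{n,i,j}=\{x\in A\mid x=f_n(\pi_i(x))(j)\}\]
is closed in $A$ and contained in $X$. Suppose that $x_\alpha\in X$ and $\alpha\ge\sup_n\min C_n$. The ordinals $\delta_n=\max(C_n\cap(\alpha+1))$ form a nonincreasing sequence, so $\delta_n=\delta_{n+1}$ for some $n$. Call this ordinal $\delta$. Then $\delta\in C_{n+1}$ and $\delta\le\alpha<C_n(\delta)$. Thus $x_\alpha$ occurs in $f_n(x_\delta)$, while $x_\delta=\pi_i(x_\alpha)$ for some $i$. So the sets $X_{n,i,j}$ cover all but countably many points of $X$, and $X$ is $F_\sigma$ in $A$.

Hence $A$ is a $Q$-set, and in particular $\CH$ fails. Every set of reals of size $\aleph_1$ is therefore zero dimensional, embeds into $\cantor$, and injects continuously into $A$. Taking preimages of $F_\sigma$ sets shows that it is a $Q$-set.
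\end{proof}

\subsection{From $Q$-Sets to Homeomorphisms}

The converse works for all cardinals.

\begin{theorem}\label{homeo}
If $\aleph_1\le\kappa<\mfq$ then $\BA_\kappa(\cantor)$ and $\BA_\kappa(\baire)$ hold.
\end{theorem}

The proof is a back and forth construction over compact sets; compare the treatment of $\lambda$-sets in \cite{HHM}. Let $Z$ be $\cantor$ or $\baire$ with its usual complete metric $d$, and fix $\kappa$-dense $A,B\subseteq Z$. Call a partial map $e$ on $Z$ {\em exact} if $x\in A\leftrightarrow e(x)\in B$ for every $x$ in its domain.

\begin{lemma}\label{pieces}
$A$ is covered by countably many compact nowhere dense sets $K$, each of which has an exact continuous injection into every nonempty open set.
\end{lemma}

\begin{proof}
For each basic open set $[s]$ fix maps $u_s:A\to B\cap[s]$ and $v_s:B\to A$ such that $v_s\circ u_s$ is the identity. Since $A$ and $B$ are $Q$-sets, these maps are Borel. So they extend to Borel maps $\bar u_s:Z\to[s]$ and $\bar v_s:Z\to Z$, by \cite[12.2]{Kechris}. Let $E$ be a countable dense set disjoint from $A$, and let
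\[G=\{x\in Z\setminus E\mid\bar v_s(\bar u_s(x))=x\text{ for all }s\}.\]
This is a Borel set containing $A$. On $G$ each $\bar u_s$ is injective. It is also exact there, since $\bar u_s(x)\in B$ implies $x=v_s(\bar u_s(x))\in A$.

By \cite[Section 13]{Kechris} there is a finer Polish topology on $G$ in which all the $\bar u_s$ are continuous. As $\kappa<\mfb$, the set $A$ is covered by countably many sets which are compact in this topology. On each of them the two topologies agree, and each is nowhere dense because it misses $E$.
\end{proof}

We also need the extension theorem of Knaster and Reichbach \cite{KR}, whose short proof we recall.

\begin{fact}\label{KR}
Let $U,V\subseteq Z$ be nonempty clopen sets. Every homeomorphism $e$ between compact nowhere dense sets $K\subseteq U$ and $L\subseteq V$ extends to a homeomorphism of $U$ onto $V$.
\end{fact}

\begin{proof}
Partition $K$ into finitely many small, nonempty, relatively clopen sets $K_i$ with small images. Choose disjoint small clopen sets $U_i\supseteq K_i$ whose union is a proper subset of $U$, and likewise $V_i\supseteq e[K_i]$ in $V$. All nonempty clopen subsets of $Z$ are homeomorphic, so we can map $U\setminus\bigcup U_i$ homeomorphically onto $V\setminus\bigcup V_i$. Repeat this inside each pair $(U_i,V_i)$, with diameters tending to $0$. The union of $e$ with all these maps is the extension.
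\end{proof}

\begin{proof}[Proof of Theorem \ref{homeo}]
The autohomeomorphisms of $Z$ are complete in the metric
\[\rho(h,h')=\sup_x\max\{d(h(x),h'(x)),\,d(h^{-1}(x),h'^{-1}(x))\}.\]
Suppose that an autohomeomorphism $h$ is exact on a compact set $F$. Let $K$ be as in Lemma \ref{pieces} and let $\varepsilon>0$. We find an $h'$ which agrees with $h$ on $F$, is exact on $F\cup K$, and has $\rho(h,h')\le\varepsilon$.

For each $n$ only finitely many $[s]$ with $|s|=n$ meet $K$. By compactness, the largest diameter of $h[[s]]$ for these $s$ tends to $0$ with $n$. Choose $m$ so that $[s]$ and $h[[s]]$ have diameter at most $\varepsilon$ whenever $|s|\ge m$ and $[s]$ meets $K$. Consider the minimal $s$ such that $|s|\ge m$ and $[s]$ meets $K$ but not $F$. The corresponding sets $[s]$ are pairwise disjoint and cover $K\setminus F$.

For each such $s$ there is an exact continuous injection of $K\cap[s]$ into $h[[s]]$. We may take its range to be nowhere dense: in the proof of Lemma \ref{pieces}, also remove from $G$ the points which some $\bar u_t$ sends into a fixed countable dense set disjoint from $B$. By Fact \ref{KR} this injection extends to a homeomorphism of $[s]$ onto $h[[s]]$. Let $h'$ be given by these homeomorphisms on the sets $[s]$, and by $h$ elsewhere. Making the replacements one at a time gives a $\rho$-Cauchy sequence, so $h'$ is a homeomorphism. It is as required.

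The same step applies to $h^{-1}$ and $h[F]$, with $A$ and $B$ interchanged. Start with the identity and $F=\emptyset$. Alternate between the compact sets covering $A$ and those covering $B$, using $\varepsilon=2^{-n}$ at step $n$. The limit homeomorphism is exact on a set which contains $A$ and whose image contains $B$. So it maps $A$ onto $B$.
\end{proof}

This completes the proof of Theorem \ref{Qintro}.

\section{Consistency}

We now prove the following.

\begin{theorem}\label{consistency}
Assume $\mathsf{GCH}$. There is a proper, cardinal preserving forcing extension in which $\cov(\Me)=\aleph_1$ and $\mfq=2^{\aleph_0}=\aleph_2$.
\end{theorem}

To make a set $X$ relatively $F_\sigma$ we add a sequence of clopen sets which converges to $X$ on the old reals. We use Laver forcing with an ultrafilter on the clopen sets. B\l aszczyk and Shelah \cite{BS} showed that forcings of this kind can avoid adding Cohen reals. Our task is to find an ultrafilter which converges to $X$ and has a stronger property that survives iteration. The guiding idea is that a random clopen set, conditioned to agree with $X$ at $k$ points, reveals at most $k$ bits about any real.

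\begin{definition}
Let $H=\prod_n2^{n^2}$. For $c<\omega$ let $Z_c$ be the compact space of slaloms $\varphi$ with $\varphi(n)\subseteq2^{n^2}$ and $|\varphi(n)|\le2^{cn}$ for all $n$. A slalom is {\em small} if it is in some $Z_c$. A point $g\in H$ {\em avoids} $\varphi$ if $g(n)\notin\varphi(n)$ for all $n$. It {\em evades} a model $N$ if for every small $\varphi\in N$ we have $g(n)\notin\varphi(n)$ for almost all $n$.
\end{definition}

Throughout, $\theta$ is a large regular cardinal. The next observation is used twice.

\begin{lemma}\label{diagonal}
Suppose that $g$ evades $N\prec H(\theta)$ and avoids $\chi$. Let $\langle\chi_n\mid n<\omega\rangle\in N$ be a sequence in $Z_c$ with $\chi_n\hook n=\chi\hook n$. Then $g$ avoids $\chi_n$ for almost all $n$.
\end{lemma}

\begin{proof}
The slalom $\psi(m)=\bigcup_{n\le m}\chi_n(m)$ is in $Z_{c+1}\cap N$. If $g(m)\notin\psi(m)$ for all $m\ge n$, then $g$ avoids $\chi_n$.
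\end{proof}

\subsection{The Ultrafilter}

Let $\Omega$ be the countable set of clopen subsets of $\cantor$, which we identify with finite codes. For a finite partial function $p$ from $\cantor$ to $2$, let $[p]$ be the set of $C\in\Omega$ whose characteristic function extends $p$. For finite $F\subseteq\cantor$ define $w_F:\Omega\to\{1,-1\}$ by $w_F(C)=(-1)^{|C\cap F|}$.

\begin{definition}
A sequence $\langle\mu_j\mid j<\omega\rangle$ of probability measures on $\Omega$ is {\em mixing} if there is a countable $D\subseteq\cantor$, called an {\em exceptional set}, such that $\int w_F\,d\mu_j\to0$ for every nonempty finite $F\subseteq\cantor\setminus D$. A set $S\subseteq\Omega$ is {\em large} if $\limsup_j\mu_j(S)>0$ for some mixing sequence.
\end{definition}

Subsequences of mixing sequences are mixing, and the sets which are not large form an ideal. Expanding the characteristic function of $[p]$ as $\prod_{x\in{\rm dom}(p)}\frac12(1\pm w_{\{x\}})$ gives
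\begin{equation}\label{equi}
\mu_j([p])\to2^{-|p|}\quad\text{whenever }{\rm dom}(p)\cap D=\emptyset.
\end{equation}
Let $\mu_j$ be uniform on the clopen sets which depend only on the first $j$ coordinates. This sequence is mixing with $D=\emptyset$. Hence every $[p]$ is large.

\begin{lemma}\label{concentrate}
If $S$ is large then there is a mixing sequence of measures which all concentrate on $S$.
\end{lemma}

\begin{proof}
Take a mixing sequence with $\inf_j\mu_j(S)>0$ and exceptional set $D$. Let $\varepsilon>0$ and let $J\subseteq\omega$ be infinite. Suppose that $F_1,\dots,F_m$ are distinct finite subsets of $\cantor\setminus D$, and that for infinitely many $j\in J$ we have $|\int_Sw_{F_l}\,d\mu_j|\ge\varepsilon$ for all $l\le m$. Note that $w_Fw_{F'}=w_{F\triangle F'}$. So for these $j$ and suitable signs, the Cauchy--Schwarz inequality gives
\[m^2\varepsilon^2\le\int\Bigl(\sum_l\pm w_{F_l}\Bigr)^2d\mu_j=m+o(1).\]
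Thus $m\le\varepsilon^{-2}$. Take such a family with $m\ge0$ maximal, and shrink $J$ to the corresponding $j$. Then every other finite $F\subseteq\cantor\setminus D$ satisfies $|\int_Sw_F\,d\mu_j|<\varepsilon$ for almost all $j\in J$.

Do this successively for $\varepsilon=1,\frac12,\frac13,\dots$ and take a diagonal subsequence. Add to $D$ the points of the countably many sets $F_l$ which were used. Along the subsequence, $\int_Sw_F\,d\mu_j\to0$ for every nonempty finite $F$ disjoint from the new $D$. The measures $\mu_j$ conditioned on $S$ are therefore as required.
\end{proof}

In particular large sets are infinite. Indeed, if $S$ is finite then outside any countable set there are $x\ne y$ with $w_{\{x,y\}}=1$ on $S$. We now come to the main lemma of this section.

\begin{lemma}\label{ultrafilter}
Assume $\CH$. Let $X\subseteq\cantor$ and let $\langle g_\delta\mid\delta<\omega_1\rangle$ be a sequence in $H$. There are a nonprincipal ultrafilter $\U$ on $\Omega$ and a parameter $\vec M$ such that:
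\begin{enumerate}
\item $[p]\in\U$ for every finite restriction $p$ of the characteristic function $1_X$.
\item Suppose that $N\prec H(\theta)$ is countable, $\U,\vec M\in N$, and $g=g_{N\cap\omega_1}$ evades $N$. If $f:\Omega\to Z_c$ is in $N$ and $g$ avoids $\lim_\U f$, then $\{C\mid g\text{ avoids }f(C)\}\in\U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a well order $<^*$ of $H(\omega_2)$. Let $\vec M=\langle M_\alpha\mid\alpha<\omega_1\rangle$ be a continuous chain of countable elementary submodels of $(H(\omega_2),\in,<^*)$ which contain $X$ and $\langle g_\delta\mid\delta<\omega_1\rangle$, with $\langle M_\beta\mid\beta\le\alpha\rangle\in M_{\alpha+1}$. By $\CH$ its union contains $H(\omega_1)$.

Call a family $\F$ of subsets of $\Omega$ {\em acceptable} if $S\cap[p]$ is large whenever $S$ is a finite intersection of members of $\F$ and $p\subseteq1_X$ is finite. The empty family is acceptable. Since the sets which are not large form an ideal, for any $S\subseteq\Omega$ we can add $S$ or $\Omega\setminus S$ to an acceptable family and keep it acceptable.

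We build a continuous increasing sequence of countable acceptable families $\F_\alpha$, starting with $\F_0=\emptyset$. The family $\F_{\alpha+1}$ is obtained from $\F_\alpha$ in two steps.
\begin{enumerate}
\item[(a)] If $\alpha$ is a limit and $g_\alpha$ evades $M_\alpha$, add $E_f=\{C\mid g_\alpha\text{ avoids }f(C)\}$ for each $c$ and each $f:\Omega\to Z_c$ in $M_\alpha$ such that $g_\alpha$ avoids $\lim_{\F_\alpha}f$.
\item[(b)] For each $S\subseteq\Omega$ in $M_\alpha$, add $S$ or $\Omega\setminus S$, preserving acceptability.
\end{enumerate}
We always make the $<^*$-least choices, so $\F_{\alpha+1}\in M_{\alpha+1}$. For limit $\alpha$ it follows that $\F_\alpha$ is an ultrafilter of the algebra $\mathcal P(\Omega)\cap M_\alpha$, so the limit in (a) is defined. This limit belongs to $M_\alpha$, since it can be computed from $f$ and $\F_{\beta+1}$ for any $\beta<\alpha$ with $f\in M_\beta$.

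\begin{claim}
Step (a) preserves acceptability.
\end{claim}

\begin{proof}[Proof of Claim]
Write $M=M_\alpha$ and $g=g_\alpha$. Finitely many functions as in (a) can be merged into one by taking pointwise unions of slaloms. So it suffices to show that $S\cap[p]\cap E_f$ is large, where $S\in\F_\alpha$, $p\subseteq1_X$ is finite, and $f:\Omega\to Z_c$ is as in (a). Let $\chi=\lim_{\F_\alpha}f$, $p_0=p\hook M$ and $p_1=p\setminus p_0$. The sets
\[S_k=S\cap[p_0]\cap\{C\mid f(C)\hook k=\chi\hook k\}\]
are large, and $\langle S_k\mid k<\omega\rangle\in M$. Working in $M$, use Lemma \ref{concentrate} to choose for each $k$ a mixing sequence $\langle\mu^k_j\mid j<\omega\rangle$ concentrating on $S_k$, together with an exceptional set. These exceptional sets are contained in $M$, so they miss ${\rm dom}(p_1)$. For $v<2^{n^2}$ put
\[a^k_j(n,v)=\mu^k_j(\{C\mid v\in f(C)(n)\}).\]
By compactness we can pass to subsequences in $j$, still inside $M$, so that
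\[|a^k_j(n,v)-a^k_n(n,v)|\le2^{-n}\quad\text{for all $k,n,v$ and all }j\ge n.\]
Let $\psi(n)$ be the set of $v$ such that $a^k_j(n,v)\ge2^{-n}$ for some $k,j\le n$. Since $\sum_va^k_j(n,v)\le2^{cn}$, we have $|\psi(n)|\le(n+1)^22^{(c+1)n}$. So $\psi$ is a small slalom in $M$.

Choose $k$ so large that $2^{2-k}<2^{-|p_1|}$ and $g(n)\notin\psi(n)$ for all $n\ge k$. Then $a^k_j(n,g(n))\le2^{1-n}$ for all $n\ge k$ and all $j$. For $n<k$ we have $a^k_j(n,g(n))=0$, because $\mu^k_j$ concentrates on $S_k$ and $g$ avoids $\chi$. Hence for every $j$,
\[\mu^k_j(\Omega\setminus E_f)\le\sum_{n\ge k}2^{1-n}=2^{2-k}.\]
Combining this with (\ref{equi}) for $p_1$, we get
\[\liminf_j\mu^k_j(S\cap[p]\cap E_f)\ge2^{-|p_1|}-2^{2-k}>0.\qedhere\]
\end{proof}

Let $\U=\bigcup_\alpha\F_\alpha$. This family is acceptable and decides every subset of $\Omega$. So it is a nonprincipal ultrafilter satisfying (1). If $N$ is as in (2) and $\delta=N\cap\omega_1$, then $N\cap H(\omega_1)\subseteq M_\delta\subseteq N$. Thus the required set was added in step (a) at stage $\delta$.
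\end{proof}

\subsection{The Single Step}

Fix $X$ and $\U$ as in Lemma \ref{ultrafilter}. A condition in $\L_\U$ is a tree $T\subseteq\Omega^{<\omega}$ with a stem, such that $\{C\mid s^\frown C\in T\}\in\U$ for every $s\in T$ extending or equal to the stem. The order is inclusion. Conditions with the same stem are compatible, so $\L_\U$ is ccc. The generic sequence $\langle C_n\mid n<\omega\rangle$ is eventually inside each member of $\U$. So an old real belongs to $X$ if and only if it belongs to the $F_\sigma$ set $\bigcup_m\bigcap_{n\ge m}C_n$.

We use the standard pure decision property: a name for an element of a finite set is decided by some condition with any prescribed stem $t$. To recall why, call a node deciding if it is the stem of such a condition. A node with $\U$-many deciding successors is deciding. So if $t$ were not deciding, there would be a condition with stem $t$ and no deciding node above $t$, which is absurd.

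\begin{lemma}\label{step}
Let $N$ and $g$ be as in Lemma \ref{ultrafilter}(2).
\begin{enumerate}
\item $\L_\U$ forces that $g$ evades $N[\dot G]$.
\item Let $T\in\L_\U\cap N$ and let $\dot\varphi\in N$ name an element of $Z_c$. Suppose that $g$ avoids $\chi\in N$, and that for each $n$ some extension of $T$ forces $\dot\varphi\hook n=\chi\hook n$. Then some extension of $T$ forces that $g$ avoids $\dot\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\dot\varphi\in N$ name an element of $Z_c$. For $t\in\Omega^{<\omega}$ let $\varphi_t(n)$ be the unique value which some condition with stem $t$ forces on $\dot\varphi(n)$. Then $\varphi_t\in Z_c$, the map $t\mapsto\varphi_t$ is in $N$, and $\varphi_t$ is the $\U$-limit of $C\mapsto\varphi_{t^\frown C}$.

Suppose that $g$ avoids $\varphi_t$. Applying Lemma \ref{ultrafilter}(2) node by node, we get a condition $T^t$ with stem $t$ such that $g$ avoids $\varphi_s$ for all $s\sqsupseteq t$ in $T^t$. An extension of $T^t$ which decides $\dot\varphi(n)$ gives it the value $\varphi_s(n)$, where $s$ is its stem. So $T^t$ forces that $g$ avoids $\dot\varphi$.

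For (1), take any condition $T$, with stem $t$. Since $\varphi_t\in N$, there is an $m$ with $g(n)\notin\varphi_t(n)$ for $n\ge m$. Apply the previous paragraph to the name obtained from $\dot\varphi$ by emptying its first $m$ values. Then $T\cap T^t$ forces $g(n)\notin\dot\varphi(n)$ for all $n\ge m$.

For (2), choose in $N$ a sequence of conditions $T_n\le T$, with stems $t_n$, such that $T_n\forces\dot\varphi\hook n=\chi\hook n$. Then $\varphi_{t_n}\hook n=\chi\hook n$. By Lemma \ref{diagonal}, $g$ avoids some $\varphi_{t_n}$, and $T_n\cap T^{t_n}$ is as required.
\end{proof}

\subsection{The Iteration}

Assume $\mathsf{GCH}$. Enumerate the small slaloms as $\langle\sigma_\xi\mid\xi<\omega_1\rangle$. For $\delta<\omega_1$ choose $g_\delta\in H$ so that, for each $\xi<\delta$, $g_\delta(n)\notin\sigma_\xi(n)$ for almost all $n$. This is possible because $2^{cn}=o(2^{n^2})$.

Let $\langle\P_\alpha\mid\alpha\le\omega_2\rangle$ be the countable support iteration whose $\alpha$th iterand is $\L_{\dot\U_\alpha}$. Here $\dot\U_\alpha$ is given by Lemma \ref{ultrafilter}, applied in the extension by $\P_\alpha$ to the fixed sequence of $g_\delta$ and to a set $\dot X_\alpha$ supplied by bookkeeping. The iterands are proper and of size $\aleph_1$. So, as usual, $\CH$ holds at each stage below $\omega_2$, and $\P_{\omega_2}$ is proper, has the $\aleph_2$-cc and forces $2^{\aleph_0}=\aleph_2$. We arrange that every subset of $\cantor$ of size at most $\aleph_1$ in the final model is $X_\alpha$ for cofinally many $\alpha$. Then $\mfq=\aleph_2$ in the final model.

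It remains to preserve evasion. The argument is an instance of Shelah's preservation method, see \cite[Chapter XVIII]{PIF} and \cite{Tools}. We give it in full because Lemma \ref{step} applies only to one particular real for each model.

Fix a countable $N\prec H(\theta)$ containing all of the objects above, including names for the parameters $\vec M$. Let $g=g_{N\cap\omega_1}$, which evades $N$. Stages of the iteration are understood to lie in $N$, and $G_\alpha$ denotes a $\P_\alpha$-generic filter.

\begin{definition}
A condition $q\in\P_\alpha$ is {\em sound} if it is $(N,\P_\alpha)$-generic and forces that $g$ evades $N[\dot G_\alpha]$. A {\em $\beta$-task} is a pair $(p,\dot\varphi)\in N$, where $p\in\P_\beta$ and $\dot\varphi$ is a $\P_\beta$-name for an element of a fixed $Z_c$. The task is {\em fulfilled} if $p\in G_\beta$ and $g$ avoids $\dot\varphi^{G_\beta}$.

Let $\alpha\le\beta$ and work in $V[G_\alpha]$. A slalom $\chi\in Z_c$ is {\em possible} for the task if for every $n$ there is an $r\le p$ with $r\hook\alpha\in G_\alpha$ which forces $\dot\varphi\hook n=\chi\hook n$. The task is {\em promising at} $\alpha$ if $g$ avoids some possible $\chi\in N[G_\alpha]$.
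\end{definition}

The possible slaloms form a closed set, which is nonempty exactly when $p\hook\alpha\in G_\alpha$.

\begin{lemma}\label{iteration}
Let $\alpha\le\beta\le\omega_2$ be in $N$. Suppose that $q\in\P_\alpha$ is sound and forces that the $\P_\alpha$-name $\tau$ denotes a $\beta$-task which is promising at $\alpha$. Then there is a sound $q'\in\P_\beta$ with $q'\hook\alpha=q$ which forces that $\tau$ is fulfilled.
\end{lemma}

\begin{proof}
We use induction on $\beta$. The case $\alpha=\beta$ is immediate, so let $\alpha<\beta$. The following claim holds for all $\alpha$, $q$ and $\tau$ as in the lemma.

\begin{claim}\label{advance}
If $\gamma\in N$ and $\alpha\le\gamma<\beta$, then there is a sound $q'\in\P_\gamma$ with $q'\hook\alpha=q$ which forces that $\tau$ is promising at $\gamma$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $q\in G_\alpha$. Let $(p,\dot\varphi)$ be the value of $\tau$, let $\chi$ witness that it is promising, and let $\dot\chi\in N$ be a name for $\chi$. In $N$ choose a $\P_\gamma$-name $\dot\psi$ for an element of $Z_c$ with the following property. Whenever $p\hook\gamma\in G_\gamma$, its value is possible for $(p,\dot\varphi)$ in $V[G_\gamma]$, and agrees with the value of $\dot\chi$ for as long as any possible slalom does. Such a name exists because the possible slaloms form a nonempty closed set.

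Given $n$, take $r\le p$ with $r\hook\alpha\in G_\alpha$ which forces both $\dot\varphi\hook n$ and $\dot\chi\hook n$ to equal $\chi\hook n$. Then $r\hook\gamma$ forces $\dot\psi\hook n=\chi\hook n$. So $(p\hook\gamma,\dot\psi)$ is a $\gamma$-task which is promising at $\alpha$. Apply the induction hypothesis to a $\P_\alpha$-name for this task. When it is fulfilled, the value of $\dot\psi$ witnesses that $\tau$ is promising at $\gamma$.
\end{proof}

\noindent\underline{Case 1}: $\beta=\gamma+1$. By the claim we may assume that $\alpha=\gamma$. Let $q\in G_\gamma$ and let $(p,\dot\varphi)$ be the value of $\tau$. Since $q$ is sound, $N[G_\gamma]\cap\omega_1=N\cap\omega_1$ and Lemma \ref{step} applies to $N[G_\gamma]$ and $g$ in $V[G_\gamma]$. Part (2) of that lemma gives an extension of $p(\gamma)$ forcing that $g$ avoids $\dot\varphi$. Let $q'(\gamma)$ name such an extension. Then $q'$ is generic because the last iterand is ccc, and it is sound by part (1).

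\smallskip
\noindent\underline{Case 2}: $\beta$ is a limit. Let $\alpha=\alpha_0<\alpha_1<\cdots$ be cofinal in $N\cap\beta$. List the dense open subsets of $\P_\beta$ in $N$ as $D_k$. List as $\dot\psi_k$ the $\P_\beta$-names in $N$ which are forced to lie in some fixed $Z_c$.

Starting from $q_0=q$ and $\tau_0=\tau$, we construct sound $q_k\in\P_{\alpha_k}$ with $q_{k+1}\hook\alpha_k=q_k$, and $\P_{\alpha_k}$-names $\tau_k$. The condition $q_k$ will force that $\tau_k$ is a $\beta$-task $(p_k,\dot\varphi_k)$ which is promising at $\alpha_k$. In addition $q_{k+1}$ will force:
\begin{enumerate}
\item[(i)] $p_{k+1}\le p_k$ and $p_{k+1}\in D_k$;
\item[(ii)] $p_{k+1}$ forces that $\dot\varphi_k(m)\subseteq\dot\varphi_{k+1}(m)$ for all $m$, and that $\dot\psi_k(m)\subseteq\dot\varphi_{k+1}(m)$ for almost all $m$;
\item[(iii)] $p_{k+1}$ forces that $g(m)\notin\dot\varphi_k(m)$ for all $m<k$.
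\end{enumerate}

Let $q_k\in G_{\alpha_k}$ and let $\chi$ witness that $\tau_k$ is promising. Let $\dot\varphi^n$ name the slalom whose value at $m$ is $\dot\varphi_k(m)$ for $m<n$, and $\dot\varphi_k(m)\cup\dot\psi_k(m)$ for $m\ge n$. These slaloms all lie in one $Z_c$. Inside $N[G_{\alpha_k}]$ choose, for all $n$, a condition $r_n\le p_k$ in $D_k$ with $r_n\hook\alpha_k\in G_{\alpha_k}$ which forces $\dot\varphi_k\hook n=\chi\hook n$, and a slalom $\chi_n$ possible for $(r_n,\dot\varphi^n)$. Each $r_n$ is in $N$ because $q_k$ is generic. Since $\chi_n\hook n=\chi\hook n$, Lemma \ref{diagonal} gives an $n\ge k$ such that $g$ avoids $\chi_n$. Then $(r_n,\dot\varphi^n)$ is promising at $\alpha_k$ and satisfies (i)--(iii). Let $\tau_{k+1}$ name this task, and obtain $q_{k+1}$ from Claim \ref{advance}.

Let $q'=\bigcup_kq_k$. This condition forces that $p_k\hook\alpha_j\in\dot G_{\alpha_j}$ for all $j$ and $k$, and that the support of $p_k$ is contained in $N\cap\beta$. As in the proof that countable support iterations preserve properness \cite[Chapter 31]{Jech}, it follows that $q'$ forces each $p_k$ into $\dot G_\beta$. By (i), $q'$ is generic. By (ii) and (iii) it forces that $g$ avoids every $\dot\varphi_k$. Hence it forces that $\tau$ is fulfilled and, by (ii), that $g$ evades $N[\dot G_\beta]$.
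\end{proof}

\begin{proof}[Proof of Theorem \ref{consistency}]
Only the value of $\cov(\Me)$ remains to be checked. Let $p\in\P_{\omega_2}$, let $\dot x$ name a point of $H$, and choose $N$ as above with $p,\dot x\in N$. The trivial condition of $\P_0$ is sound, and the task consisting of $p$ and the empty slalom is promising at $0$. By Lemma \ref{iteration}, some extension of $p$ forces that $g_{N\cap\omega_1}$ evades $N[\dot G]$. In particular it forces $g_{N\cap\omega_1}(n)\ne\dot x(n)$ for almost all $n$. So in the final model $H$ is covered by the $\aleph_1$ meager sets
\[\{x\in H\mid x(n)\ne g_\delta(n)\text{ for almost all }n\},\qquad\delta<\omega_1.\qedhere\]
\end{proof}

\begin{corollary}\label{borel}
In this model $\BA(\cantor)$ holds and every strong measure zero set is countable.
\end{corollary}

\begin{proof}
$\BA(\cantor)$ holds by Theorem \ref{Qintro}. The set $\{g_\delta\mid\delta<\omega_1\}$ does not have strong measure zero in $H$. Otherwise there would be sequences $s_n$ of length $n+1$ such that each $g_\delta$ extends infinitely many of them, and then $n\mapsto s_n(n)$ would agree infinitely often with every $g_\delta$. Homeomorphisms of compact metric spaces preserve strong measure zero, and $H$ is homeomorphic to $\cantor$. So some $\aleph_1$-dense subset of $\cantor$ fails to have strong measure zero, and by $\BA(\cantor)$ they all fail. But an uncountable strong measure zero set would yield an $\aleph_1$-dense one, by taking countably many translates of a subset of size $\aleph_1$.
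\end{proof}

This determines the effect of $\BA(\cantor)$ on Cicho\'n's diagram. By Fact \ref{qfacts} it makes $\mfb$, $\non(\Null)$ and the cardinals above them greater than $\aleph_1$. It does not do so for $\cov(\Me)$, $\add(\Me)$ or $\add(\Null)$, by Theorem \ref{consistency}. Nor does it for $\cov(\Null)$, since $\mathfrak p>\aleph_1=\cov(\Null)$ is consistent, as noted in \cite{Lip}.

\section{The Lipschitz Axioms}

A map $f$ between subsets of $\baire$ is {\em Lipschitz} if $x\hook k=y\hook k$ always implies $f(x)\hook k=f(y)\hook k$. For $Z=\cantor$ or $\baire$, the axiom $\BA_{\rm Lip}(Z)$ of \cite{Lip} says that for all $\aleph_1$-dense $A,B\subseteq Z$ there is a Lipschitz injection of $A$ into $B$. The axiom $\overline{\BA}_{\rm Lip}(\baire)$ asks for a Lipschitz bijection. Such maps automatically extend to the whole space. By \cite[Theorem 3.4]{Lip},
\[\overline{\BA}_{\rm Lip}(\baire)\Rightarrow\BA_{\rm Lip}(\baire)\Rightarrow\BA_{\rm Lip}(\cantor).\]
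To prove Theorem \ref{lipintro} we therefore assume $\BA_{\rm Lip}(\cantor)$ for the rest of the section. By Lemma \ref{reduction} and Theorem \ref{Qthm} we have $\mfq>\aleph_1$, and so $\mfb>\aleph_1$.

We use the following coding. Given $R=\{f_\xi\mid\xi<\omega_1\}\subseteq\baire$, enumerated without repetition, fix bijections $e_\alpha:\omega\to\alpha$ for infinite $\alpha<\omega_1$. Let $b_\alpha(k)\in\omega$ code $\langle f_{e_\alpha(i)}\hook(k+1)\mid i\le k\rangle$. Write $R^*$ for the set of all $b_\alpha$, and $b^{(i)}$ for $f_{e_\alpha(i)}$ when $b=b_\alpha$. The $b_\alpha$ are distinct, and $R=\{b^{(i)}\mid b\in Y,\ i<\omega\}$ for every uncountable $Y\subseteq R^*$.

Item (1) below rests on the observation from \cite{Lip} that Lipschitz maps do not increase the width of a tree.

\begin{lemma}\label{liplemma}
Let $B\subseteq\baire$ be uncountable.
\begin{enumerate}
\item For all $l_0<l_1<\cdots$ there is an uncountable $B'\subseteq B$ such that $|\{b\hook l_k\mid b\in B'\}|\le2^k$ for every $k$.
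\item Every $A\subseteq\baire$ of size $\aleph_1$ has a Lipschitz injection into $B$.
\end{enumerate}
Moreover, $\add(\Null)>\aleph_1$.
\end{lemma}

\begin{proof}
First we prove (2) when $B\subseteq\cantor$. The map $x\mapsto0^{x(0)}10^{x(1)}1\cdots$ is a Lipschitz injection of $A$ into some $\aleph_1$-dense subset of $\cantor$. Some subset of $B$ is $\aleph_1$-dense in a perfect set $P$, and the canonical homeomorphism of $\cantor$ onto $P$ is Lipschitz. Pull this subset back to $\cantor$, apply the axiom, and compose.

For (1), since $\mfb>\aleph_1$ we may assume that $B$ lies in a compact set. Writing entries in binary, in blocks of fixed lengths, embeds $B$ into $\cantor$ so that $b\hook l_k$ is determined by the first $l'_k$ bits, for some $l_0'<l_1'<\cdots$. Take $\aleph_1$ many binary sequences which vanish off $\{l'_k\mid k<\omega\}$. They have at most $2^k$ restrictions to $l'_k$. The same is true of their image under a Lipschitz injection into the copy of $B$.

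For (2) in general, let $m_k=k(k+1)/2$ and take $B'$ from (1) with $l_k=m_{k+1}$. For $b\in B'$ define $c(b)\in\cantor$ by using the $k$ bits in $[m_{k-1},m_k)$ to record $b\hook l_k$, for each $k\ge1$. If $c(b)$ and $c(b')$ first differ in this block, then $b$ and $b'$ agree up to $l_{k-1}=m_k$. So $c^{-1}$ is a Lipschitz injection from an uncountable subset of $\cantor$ into $B$, and the first paragraph applies.

Finally, given $R\subseteq\baire$ of size $\aleph_1$, apply (1) to $R^*$ with $l_k=k+1$. The slalom $\varphi(k)=\{b^{(i)}(k)\mid b\in B',\ i\le k\}$ has $|\varphi(k)|\le(k+1)2^k$ and captures every member of $R$. Now use Fact \ref{slalom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lipintro}]
It remains to find a Lipschitz bijection between given $\aleph_1$-dense sets $A,B\subseteq\baire$. Let $A_m=\{x\in A\mid x(0)=m\}$.

\begin{claim}
For every $m$ and every $\aleph_1$-dense $R\subseteq\baire$ there are Lipschitz injections $h_n:A_m\to R$, $n<\omega$, whose ranges cover $R$ and such that each $R\setminus h_n[A_m]$ is $\aleph_1$-dense.
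\end{claim}

\begin{proof}[Proof of Claim]
Partition $R$ into $\aleph_1$-dense sets $R_0,R_1,R_2$. By symmetry it suffices to cover $R_0$ by the ranges of countably many Lipschitz injections from $A_m$ into $R_0\cup R_1$.

Let $f:A_m\to R_0^*$ be a Lipschitz injection. For $i<\omega$ and $s\in\omega^i$, the map $x\mapsto f(x)^{(i)}$ is Lipschitz on $\{x\mid f(x)^{(i)}\hook i=s\}$. The ranges of these maps cover $R_0$. Restrict each of them to an injection with the same range. Since $A_m$ is a $Q$-set, the domain of each restriction is a countable union of closed subsets of $A_m$. So it is enough to extend a Lipschitz injection $u:F\to R_0$, with $F$ nonempty and closed in $A_m$, to one from $A_m$ into $R_0\cup R_1$.

Let $T$ be the tree of initial segments of members of $F$. For $t\in T$ let $\tilde u(t)=u(x)\hook|t|$, where $x$ is any point of $F\cap[t]$. The set $A_m\setminus F$ is partitioned by the sets $A\cap[t^\frown j]$ with $\emptyset\ne t\in T$ and $t^\frown j\notin T$. Choose pairwise disjoint $\aleph_1$-dense sets $R_{t,j}\subseteq R_1$. Using Lemma \ref{liplemma}(2), extend $u$ to $h$ by mapping each $A\cap[t^\frown j]$ into $R_{t,j}\cap[\tilde u(t)]$ with a Lipschitz injection. Then $h$ is injective. Suppose $x\hook k=y\hook k$. If this sequence is in $T$, then $h(x)\hook k=\tilde u(x\hook k)=h(y)\hook k$. Otherwise $x$ and $y$ lie in the same piece. So $h$ is Lipschitz.
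\end{proof}

Let $B_\emptyset=B$. Given $\sigma\in\omega^m$ and the $\aleph_1$-dense set $B_\sigma$, let $h_{\sigma^\frown n}:A_m\to B_\sigma$, $n<\omega$, be as in the claim, and put $B_{\sigma^\frown n}=B_\sigma\setminus h_{\sigma^\frown n}[A_m]$. For each $b\in B$ the set $\{z\in\baire\mid\exists m\ b\notin B_{z\hook m}\}$ is open and dense. As $\cov(\Me)\ge\add(\Null)>\aleph_1$, some $z$ lies in all of these sets. Then $\bigcup_mh_{z\hook(m+1)}$ is a bijection from $A$ onto $B$. It is Lipschitz because it is Lipschitz on each $A_m$.
\end{proof}

\section{Open Questions}

We now know that $\BA$ and $\BA_{\rm Lip}(\cantor)$ both imply $\add(\Null)>\aleph_1$ and $\mfq>\aleph_1$. The following question from \cite{Lip} is not settled by our arguments.

\begin{question}
Does either of $\BA$ and $\BA_{\rm Lip}(\cantor)$ imply the other?
\end{question}

The fourth axiom of \cite{Lip}, $\overline{\BA}_{\rm Lip}(\cantor)$, says that each $\aleph_1$-dense subset of $\cantor$ is a countable union of Lipschitz images of any other. It follows from the three axioms in Theorem \ref{lipintro}. The diagram in \cite{Lip} also has an arrow from it to $\BA_{\rm Lip}(\cantor)$, but no proof is given there and we do not have one.

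\begin{question}
Does $\overline{\BA}_{\rm Lip}(\cantor)$ imply $\BA_{\rm Lip}(\cantor)$, or at least $\mfq>\aleph_1$?
\end{question}

The proofs of Lemma \ref{lists} and Theorem \ref{Qthm} use that proper initial segments of $\omega_1$ are countable.

\begin{question}
Let $\kappa>\aleph_1$. Does $\BA_\kappa(\mathbb R)$ imply $\add(\Null)>\kappa$? Does $\BA_\kappa(\cantor)$ imply $\mfq>\kappa$?
\end{question}

\begin{thebibliography}{99}

\bibitem{ARS85} U. Abraham, M. Rubin and S. Shelah, On the consistency of some partition theorems for continuous colorings, and the structure of $\aleph_1$-dense real order types, {\em Ann. Pure Appl. Logic} 29 (1985), 123--206.

\bibitem{AS81} U. Avraham and S. Shelah, Martin's axiom does not imply that every two $\aleph_1$-dense sets of reals are isomorphic, {\em Israel J. Math.} 38 (1981), 161--176.

\bibitem{BB89} S. Baldwin and R. E. Beaudoin, Countable dense homogeneous spaces under Martin's axiom, {\em Israel J. Math.} 65 (1989), 153--164.

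\bibitem{BMZ} T. Banakh, M. Machura and L. Zdomskyy, On critical cardinalities related to $Q$-sets, arXiv:1306.0204.

\bibitem{BJ} T. Bartoszy\'nski and H. Judah, {\em Set Theory: On the Structure of the Real Line}, A K Peters, 1995.

\bibitem{Baum73} J. E. Baumgartner, All $\aleph_1$-dense sets of reals can be isomorphic, {\em Fund. Math.} 79 (1973), 101--106.

\bibitem{BS} A. B\l aszczyk and S. Shelah, Regular subalgebras of complete Boolean algebras, {\em J. Symbolic Logic} 66 (2001), 792--800.

\bibitem{Brendle} J. Brendle, Dow's principle and $Q$-sets, {\em Canad. Math. Bull.} 42 (1999), 13--24.

\bibitem{DS} K. J. Devlin and S. Shelah, A weak version of $\diamondsuit$ which follows from $2^{\aleph_0}<2^{\aleph_1}$, {\em Israel J. Math.} 29 (1978), 239--247.

\bibitem{Tools} M. Goldstern, Tools for your forcing construction, in {\em Set Theory of the Reals}, Israel Math. Conf. Proc. 6 (1993), 305--360.

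\bibitem{HHM} R. Hern\'andez-Guti\'errez, M. Hru\v{s}\'ak and J. van Mill, Countable dense homogeneity and $\lambda$-sets, {\em Fund. Math.} 226 (2014), 157--172.

\bibitem{Jech} T. Jech, {\em Set Theory}, third millennium edition, Springer, 2003.

\bibitem{JS91} H. Judah and S. Shelah, $Q$-sets, Sierpi\'nski sets, and rapid filters, {\em Proc. Amer. Math. Soc.} 111 (1991), 821--832.

\bibitem{Kechris} A. S. Kechris, {\em Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{KR} B. Knaster and M. Reichbach, Notion d'homog\'en\'eit\'e et prolongements des hom\'eomorphies, {\em Fund. Math.} 40 (1953), 180--193.

\bibitem{KV} W. Kubi\'s and B. Vejnar, Covering an uncountable square by countably many continuous functions, {\em Proc. Amer. Math. Soc.} 140 (2012), 4359--4368.

\bibitem{Notaro} L. Notaro, Open colorings and Baumgartner's axiom, arXiv:2601.01166.

\bibitem{PIF} S. Shelah, {\em Proper and Improper Forcing}, second edition, Springer, 1998.

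\bibitem{SW87} J. Stepr\=ans and W. S. Watson, Homeomorphisms of manifolds with prescribed behaviour on large dense sets, {\em Bull. London Math. Soc.} 19 (1987), 305--310.

\bibitem{weakBA} C. B. Switzer, Weak Baumgartner axioms and universal spaces, arXiv:2502.10029.

\bibitem{Lip} C. B. Switzer, Variants of Baumgartner's axiom for Lipschitz functions on Baire and Cantor space, arXiv:2510.07917.

\bibitem{Tod88} S. Todor\v{c}evi\'c, Oscillations of real numbers, in {\em Logic Colloquium '86}, North-Holland, 1988, 325--331.

\bibitem{Tod89} S. Todor\v{c}evi\'c, {\em Partition Problems in Topology}, Contemp. Math. 84, Amer. Math. Soc., 1989.

\bibitem{Walks} S. Todor\v{c}evi\'c, {\em Walks on Ordinals and Their Characteristics}, Birkh\"auser, 2007.

\end{thebibliography}

\end{document}
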